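\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stochastic curve shortening flow on the line]{Ergodic measures, sharp polynomial stability and Edwards--Wilkinson fluctuations of stochastic curve shortening flow on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stochastic curve shortening flow, moment estimates, invariant measures, hydrodynamic limit, non-equilibrium fluctuations.}

\begin{abstract}
For curve shortening flow of entire planar graphs with spatially stationary additive noise of arbitrary strength, we prove stretched exponential moment bounds for the slope, uniformly in time. They yield one ergodic measure for each mean slope, which is approached from affine data at the optimal rate $t^{-1/4}$. We also show that the flow becomes an anisotropic curvature flow on large scales, and that its fluctuations converge to a linear stochastic heat equation, also far from equilibrium.
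\end{abstract}

\maketitle

\section{Introduction and preliminaries}

This paper concerns the behaviour at large times and distances of an infinitely long graph that moves by curve shortening flow with additive noise,
\begin{equation}\label{spde}
du=(\arctan u_x)_x\,dt+dW,\qquad W(t,x)=\int_0^t\!\!\int_\R\kappa(x-y)\,\xi(ds,dy),\quad x\in\R .
\end{equation}
Here $\xi$ is white noise on $\R^2$, and $\kappa\in C_c^\infty(\R)$ satisfies $\sigma:=\int\kappa\neq0$. The noise is not assumed to be small.

On a bounded interval the model was introduced and shown to be ergodic in \cite{ER}. Es-Sarhir, von Renesse and Stannat \cite{ERS} proved that the $H^1$-norm has a moment of order $\frac12$ under the invariant measure, and deduced a polynomial bound for the relaxation. Related singular diffusions are treated in \cite{LT,SST,BT}. These rates depend on the Poincar\'e inequality and degenerate as the domain grows. On the line one expects the picture of Edwards and Wilkinson: a one-parameter family of equilibria, and Gaussian height fluctuations of size $t^{1/4}$. The obstacle is that the flux $\arctan u_x$ is bounded. The energy estimate therefore controls only the first moment of the slope, whereas the inverse of the diffusivity is $1+u_x^2$.

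We establish this picture. Theorem \ref{moment} bounds all moments of the slope uniformly in time. Theorem \ref{stab} and Corollary \ref{class} give the ergodic measures, their attractivity and the rate $t^{-1/4}$, which is optimal by Corollary \ref{flat}. The main application is Theorem \ref{fluct}. For any $C^1$ initial profile of bounded slope, the rescaled graph $U_L(t,x)=L^{-1}u(L^2t,Lx)$ converges to $\bar u$, and $\sqrt L\,(U_L-\E U_L)$ converges to $h$, where
\begin{equation}\label{limits}
\bar u_t=\bar a(\bar u_x)_x,\qquad h_t=\bigl(\bar a'(\bar u_x)h_x\bigr)_x+\sigma\xi .
\end{equation}
The effective flux $\bar a$ is $C^1$, with $0<\bar a'<1$ and $\bar a(\pm\infty)=\pm\pi/2$. So the limit curve moves by its curvature times the mobility $(1+\bar u_x^2)\bar a'(\bar u_x)$, which is positive and not constant. Fluctuations are centred at the expectation. For affine data this is the same as centring at $\bar u$, but we do not prove that the two centrings are equivalent in general.

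The closest earlier work is that of Cardaliaguet, Dirr and Souganidis \cite{CDS}. They prove the analogue of the first limit in \eqref{limits}, in any dimension, for strongly monotone fluxes, a class that excludes \eqref{spde}. For lattice interfaces, hydrodynamic limits are proved in \cite{FS,AD,Da}, equilibrium fluctuations in \cite{GOS}, and one-dimensional non-equilibrium fluctuations in \cite{CY}. Those dynamics are reversible for explicit Gibbs measures, while no formula for an invariant measure of \eqref{spde} is available. For the ergodic theory of the stochastic Burgers equation on the line see \cite{DGR}.

Our main tool is Lemma \ref{order}, which turns an inequality between time-integrated fluxes into a pointwise inequality between slopes. It needs no lower bound on the diffusivity. It rests on Sturm's principle for sign changes \cite{Ma}, whose use for gradient bounds is familiar from \cite{An}. Passing a Lipschitz bound from large to small scales is an idea of Avellaneda and Lin \cite{AL}, used for interface dynamics in \cite{AD}. The derivation of fluctuations from homogenization of the linearized equation goes back to \cite{NS,GOS}.

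\medskip
We write $a=\arctan$, $w=u_x$ and $\la x\ra=(1+x^2)^{1/2}$. Let $\X$ be the space of continuous functions of at most polynomial growth, with locally uniform convergence. A solution on $[s,\infty)$ is a function $u$ such that $u$ and $w$ are continuous and grow polynomially, locally uniformly in time, and $(u-W)_t=a(w)_x$ holds classically for $t>s$. The initial time is $0$ unless stated otherwise. The symmetry $(u,\xi)\mapsto(-u,-\xi)$ turns upper bounds into lower bounds.

The \emph{potential} of two solutions $u,\tilde u$ with the same noise is
\[
\Phi[u,\tilde u](t,x)=\int_0^x(u-\tilde u)(0,y)\,dy+\int_0^t\bigl(a(w)-a(\tilde w)\bigr)(r,x)\,dr .
\]
With $b=\int_0^1a'(\theta w+(1-\theta)\tilde w)\,d\theta$ it satisfies
\begin{equation}\label{lin}
\Phi_x=u-\tilde u,\qquad \Phi_t=b\,\Phi_{xx},\qquad 1\le b^{-1}\le 1+w^2+\tilde w^2 .
\end{equation}
Whenever $0<b\le1$, the functions $x^2+2t$ and $e^{\theta x+\theta^2t}$ are supersolutions of $\Phi_t=b\Phi_{xx}$. Hence the maximum principle holds in the class of polynomial growth. Put
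\[
[f]_T=\sup_x\frac{|f(x)|}{\sqrt T+|x|}.
\]
If a solution $\Phi$ has $\Phi(0,0)=0$, then $|\Phi(0,x)|\le[\Phi_x(0,\cdot)]_T\,(T/2+x^2)$, and so
\begin{equation}\label{fluxcomp}
|\Phi(T,0)|\le 3T\,[\Phi_x(0,\cdot)]_T .
\end{equation}

\begin{lemma}\label{wp}
Almost surely, every initial function with derivative in $\X$ has a unique solution. Initially ordered slopes remain ordered. If $|w(0,x)|+\sum_{j=1}^3|\partial_x^jW(t,x)|\le N\la x\ra$ for $t\le T$, then
\begin{equation}\label{crude}
|w(t,x)|\le CN(1+T)^2\la x\ra\qquad\text{for }t\le T .
\end{equation}
Interior H\"older norms of $w$ are controlled by local bounds on $|w|$ and local H\"older norms of the spatial derivatives of $W$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{lin}. The spatial derivatives of $W$ are locally H\"older continuous and grow at most linearly. The function $y=w-W_x$ has to solve
\[
y_t=\bigl(a'(w)(y_x+W_{xx})\bigr)_x=a'(w)(y_{xx}+W_{xxx})+a''(w)w_x^2 .
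\]
First replace $w(0,\cdot)$ and $W_x$ by smooth periodic approximations. At a point where $y$ touches a spatially convex barrier $Y\ge|W_x|$ from below, we have $w\ge0$. Thus $a''(w)\le0$ and $y_t\le Y_{xx}+|W_{xxx}|$ there. Consequently $|y|\le Y$ for
\[
Y=N(1+t)\la x\ra+N(t+t^2/2).
\]
For data bounded by $N\la x\ra^k$ we use $Y=Ne^{C_kt}\la x\ra^k$ instead. The equations are therefore uniformly parabolic on compact sets, uniformly in the approximation. The De Giorgi--Nash and Schauder estimates \cite{LSU} give solvability, the interior bounds and equicontinuity up to $t=0$. We pass to the limit, which preserves the order of slopes, and recover $u$ by integration.
\end{proof}

By Brownian scaling and Fernique's theorem, the contribution of $W$ to $N$ exceeds $\lambda\sqrt T$ with probability at most $Ce^{-c\lambda^2}$.

For $b=a'(w)$ and $\varphi\in C_c^\infty(\R)$ we shall use the backward equation
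\begin{equation}\label{back}
\psi_s+(b\psi_x)_x=0\quad(s<t),\qquad\psi(t)=\varphi .
\end{equation}
It preserves mass and positivity. The energy estimate with weight $e^{|x|}$ only uses $b\le 1$. Since $1/b$ grows polynomially, $\psi$ and $\psi_x$ are square integrable in space-time against any polynomial weight. This justifies the integrations by parts below.

Call a functional $F$ of the noise \emph{$\Lambda$-Lipschitz} if $|F(\xi+k)-F(\xi)|\le\Lambda\|k\|_{L^2(\R^2)}$ for all $k$. Such an $F$ has a Malliavin derivative $\mathcal DF$, given by its directional derivatives. For $\theta\in\R$ and $2\le p<\infty$ it satisfies (see \cite{Bo,Us})
\begin{equation}\label{gauss}
\E e^{\theta(F-\E F)}\le e^{\theta^2\Lambda^2/2},\qquad \E|F-\E F|^p\le C_p\,\E\|\mathcal DF\|_{L^2(\R^2)}^p .
\end{equation}

\begin{lemma}\label{lip}
Let the initial function be deterministic and let $\varphi$ be bounded with compact support. Then $\la u(t),\varphi\ra$ is $C\sqrt t\,\|\varphi\|_2$-Lipschitz, and
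\[
A(t,x):=\int_0^ta(w(r,x))\,dr
\]
is $Ct^{3/4}$-Lipschitz. If $\varphi$ is smooth, then $\mathcal D_{s,y}\la u(t),\varphi\ra=(\check\kappa*\psi(s))(y)$ for $0<s<t$, where $\check\kappa(x)=\kappa(-x)$.
\end{lemma}

\begin{proof}
The shift by $k$ changes $u$ by a function $f$ with $f(0)=0$ and $f_t=(b^kf_x)_x+\kappa*k$, where $b^k$ is as in \eqref{lin}. Testing with $e^{-\delta\la x\ra}f$ and letting $\delta\to0$ gives
\[
\|f(t)\|_2^2+\int_0^t\!\!\int b^kf_x^2\le Ct\|k\|^2 .
\]
This proves the first claim. The change of $A(t,\cdot)$ is $G=\int_0^tb^kf_x\,dr$, and $G_x=f(t)-\int_0^t\kappa*k\,dr$. Hence $\|G\|_2\le Ct\|k\|$ and $\|G_x\|_2\le C\sqrt t\|k\|$. The second claim follows from $\|G\|_\infty^2\le\|G\|_2\|G_x\|_2$.

Finally, for the shift by $\theta k$ we have
\[
\la f(t),\varphi\ra=\theta\int_0^t\la\kappa*k,\psi\ra\,ds+\int_0^t\!\!\int(b-b^{\theta k})f_x\psi_x .
\]
The last term is bounded by $C|\theta|\bigl(\iint(b-b^{\theta k})^2\psi_x^2/b^{\theta k}\bigr)^{1/2}$. This is $o(\theta)$ by dominated convergence, since $f_x\to0$ in $L^2_{loc}$ and $1/b^{\theta k}$ has a polynomial bound that is uniform in $|\theta|\le1$.
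\end{proof}

\section{Moment estimates for the slope}

Let $u^{\rho,s}$ be the solution that equals $\rho x$ at time $s$, and let $w^{\rho,s}$ be its slope. For $s=0$ we write $u^\rho$, $w^\rho$ and $A^\rho$. The field $v^\rho=u^\rho-\rho x=W+A^\rho_x$ is stationary in $x$ and has mean zero. From now on constants may depend on $\kappa$ and on a bound $M$ for the initial slopes.

\begin{theorem}\label{moment}
There is a universal $\alpha>0$ such that every solution with $|w(0,\cdot)|\le M$ satisfies
\[
\sup_{t\ge0,\;x_0\in\R}\ \E\exp\Bigl(\sup_{|x-x_0|\le1}|w(t,x)|^\alpha\Bigr)\le C .
\]
\end{theorem}

The proof takes three lemmas, none of which uses a lower bound on $b$. We make no attempt to optimize the exponents. The first lemma shows that the graph is flat on the diffusive scale.

\begin{lemma}\label{height}
For $T\ge1$, $0\le t\le T$ and $\lambda\ge1$,
\[
\PP\bigl([v^\rho(t)]_T>\lambda T^{-1/8}\bigr)\le CT^4\exp(-c\lambda T^{1/24}).
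\]
In particular $\E[v^\rho(t)]_T\le CT^{-1/8}$.
\end{lemma}

\begin{proof}
We drop the index $\rho$ and put $q=\|\kappa\|_2^2$. By \eqref{crude} and Lemma \ref{lip}, $v$ and $w$ have Gaussian tails on bounded time intervals. Let $F$ be smooth, with derivatives of at most exponential growth. It\^o's formula and an integration by parts, using stationarity, give
\begin{equation}\label{ito}
\frac d{dt}\E F(v)=\E\Bigl[F''(v)\Bigl(\frac q2-(w-\rho)\bigl(a(w)-a(\rho)\bigr)\Bigr)\Bigr].
\end{equation}
There is $c_0>0$ with $(p-\rho)(a(p)-a(\rho))\ge c_0(|p-\rho|-1)$ for all $p$. Set $C_0=c_0+q/2$, $\theta=T^{-1/3}$ and $Y(t)=\E\cosh\theta v(t,0)$. Then
\[
Y'\le\theta^2\bigl(C_0Y-c_0\,\E[|v_x|\cosh\theta v]\bigr).
\]
Let $\bar v$ be the average of $v$ over $[0,\ell]$, where $\ell=c_0/(2C_0\theta)$. Since $v$ attains this value,
\[
\cosh\theta v(t,0)\le\cosh\theta\bar v+\theta\int_0^\ell|v_x|\cosh\theta v\,dx .
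\]
Taking expectations, we obtain $Y'\le C_0\theta^2(2\,\E\cosh\theta\bar v-Y)$. By Lemma \ref{lip} and \eqref{gauss}, $\E\cosh\theta\bar v\le\exp(C\theta^2T/\ell)\le C$. Hence $Y\le C$ on $[0,T]$.

The Cauchy--Schwarz inequality and \eqref{crude} now yield
\[
\E\sup_{[0,1]}\cosh(\theta v/2)\le\E\int_0^1(1+|v_x|)\cosh(\theta v/2)\,dx\le CT^3 .
\]
A union bound over the intervals $[j,j+1]$ bounds the probability in question by $CT^3\sum_{j\in\mathbb Z}\exp\bigl(-\frac\lambda4T^{-11/24}(\sqrt T+|j|)\bigr)$, which gives the claim.
\end{proof}

Let $\eps=\rho'-\rho>0$. The potential of $u^{\rho'}$ and $u^\rho$ is $\eps x^2/2+A^{\rho'}-A^\rho$. The maximum principle and the order of slopes give
\begin{equation}\label{G}
0\le A^{\rho'}-A^\rho\le\eps t,\qquad(A^{\rho'}-A^\rho)_{xx}\ge-\eps .
\end{equation}

\begin{lemma}\label{flux}
There is an odd, nondecreasing, $1$-Lipschitz function $\bar a$ with $|\bar a|<\pi/2$ and $\bar a(\infty)=\pi/2$ such that, for $T=2^k$, $k\ge0$,
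\[
\PP\bigl(|A^\rho(T,0)-T\bar a(\rho)|>CT^{7/8}\bigr)\le2\exp(-cT^{1/4}).
\]
\end{lemma}

\begin{proof}
Let $m(T)=\E A^\rho(T,0)$. Apply \eqref{fluxcomp} on $[T,2T]$ to the potential of $u^\rho$ and $u^{\rho,T}$. By Lemma \ref{height},
\[
|m(2T)-2m(T)|\le3T\,\E[v^\rho(T)]_T\le CT^{7/8}.
\]
So $m(T)/T$ converges along powers of two to a limit $\bar a(\rho)$, with error $CT^{-1/8}$. The tail bound follows from Lemma \ref{lip} and \eqref{gauss}. Monotonicity and the Lipschitz bound follow from \eqref{G}, and oddness from symmetry.

Let $Z$ be the value of $w^\rho(\cdot,0)$ at an independent time, uniformly distributed in $[0,T]$. By \eqref{ito} with $F(v)=v^2$,
\[
\E\bigl[(Z-\rho)(a(Z)-a(\rho))\bigr]\le q/2 .
\]
Thus $\E|Z|\le C$, and by concavity $\E a(Z)\le a(\E|Z|)\le a(C)$. This shows $\bar a(\rho)<\pi/2$. For $K<\rho$ the same inequality gives $(\rho-K)\,\E(a(K)-a(Z))_+\le q/2$. Hence $\bar a(\rho)\ge a(K)-q/(2(\rho-K))$, and $\bar a(\infty)=\pi/2$.
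\end{proof}

The third lemma holds for each realization of the noise.

\begin{lemma}\label{order}
Let $\rho<\rho'$, $\gamma>0$ and $0\le R\le\sqrt T$. Let $u$ be a solution with $[u(0,x)-\rho x]_T\le\gamma$, and suppose that
\[
A^{\rho'}(T,0)-A^\rho(T,0)\ge16\gamma T+2(\rho'-\rho)R\sqrt T .
\]
Then $w(T,x)\le w^{\rho'}(T,x)$ for $|x|\le R$.
\end{lemma}

\begin{proof}
Put $\eps=\rho'-\rho$ and $G=(A^{\rho'}-A^\rho)(T,\cdot)$. By \eqref{G} and Taylor's formula, $|G'|\le\eps\sqrt{2T}$. So $G\ge16\gamma T$ on $[-R,R]$. A translation by at most $\sqrt T$ at most doubles $[\,\cdot\,]_T$. After translating and renaming $2\gamma$ as $\gamma$, it suffices to show that $G(0)\ge8\gamma T$ implies $w(T,0)\le w^{\rho'}(T,0)$. Note that then $\eps\ge8\gamma$ by \eqref{G}.

Let $\Phi=\Phi[u,u^{\rho'}]$. By \eqref{fluxcomp},
\[
\Phi(T,0)=\Phi[u,u^\rho](T,0)-G(0)\le-5\gamma T .
\]
Initially $\Phi_x(0,x)=-\eps x+e(x)$ with $|e(x)|\le\gamma(\sqrt T+|x|)$. Hence $\Phi\le\gamma T/2-3\gamma x^2$ at time $0$. This bound persists, since concave functions are supersolutions.

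Assume that $\Phi_{xx}(T,0)>0$, and let $p=\Phi_x(T,0)$. Choose $k\in(\Phi(T,0),-4\gamma T)$ so close to $\Phi(T,0)$ that the solution $\Psi=\Phi-px-k$ is positive at two points $(T,x_\pm)$ with $x_-<0<x_+$. It is negative at $(T,0)$, and on the lateral sides of a wide rectangle $[0,T]\times[-n,n]$.

By the maximum principle, each component of $\{\Psi>0\}$ or $\{\Psi<0\}$ in the rectangle meets the parabolic boundary. So there are paths in $\{\Psi>0\}$ from $(T,x_\pm)$ to points $(0,y_\pm)$. There is also a path in $\{\Psi<0\}$ from $(T,0)$ to the parabolic boundary. It crosses neither of the other two, so it ends on $\{t=0\}$ strictly between $y_-$ and $y_+$. Therefore $\Psi(0,\cdot)$ has a negative local minimum, at a point $y$ say. There $p=-\eps y+e(y)$, and
\begin{align*}
-4\gamma T>\Phi(0,y)-py&=\frac\eps2y^2+\int_0^y\bigl(e(x)-e(y)\bigr)dx\\
&\ge4\gamma y^2-2\gamma|y|(\sqrt T+|y|)\ge-\frac{\gamma T}2 .
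\end{align*}
This contradiction shows that $(w-w^{\rho'})(T,0)=\Phi_{xx}(T,0)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
We have $w^{-M}\le w\le w^M$. By symmetry and stationarity it suffices to bound $w^{M,-S}(0,\cdot)$ from above on $[-1,1]$, uniformly in $S\ge0$.

By Lemma \ref{flux} there is $M'>M$ with $\delta:=\bar a(M')-\bar a(M)>0$. Let $T_k=2^k$, and choose $\rho_k\in(M,M']$ such that
\[
\bar a(\rho_k)=\bar a(M)+\delta\,T_k^{-1/10}.
\]
The sequence $\rho_k$ decreases. Fix $S\in[T_k,T_{k+1}]$. We apply Lemma \ref{order} on $[-T_k,0]$ to $u^{\rho_{k+1},-S}$, with $\rho=\rho_{k+1}$, $\rho'=\rho_k$, $\gamma=T_k^{-1/8}$ and $R=1$. Outside the exceptional events of Lemmas \ref{height} and \ref{flux}, the hypothesis on the initial function holds, and the flux difference is at least $cT_k^{9/10}-CT_k^{7/8}$. For large $k$ this is more than the lemma requires. Hence, for all $k$,
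\[
\PP\bigl(w^{\rho_{k+1},-S}(0,\cdot)\le w^{\rho_k,-T_k}(0,\cdot)\text{ on }[-1,1]\bigr)\ge1-C\exp(-T_k^{1/25}).
\]

Now let $S\in[T_n,T_{n+1}]$ with $n\ge k$. Summing the exceptional probabilities, we find that
\[
w^{M,-S}\le w^{\rho_{n+1},-S}\le w^{\rho_n,-T_n}\le\dots\le w^{\rho_k,-T_k}\le CT_k^3
\]
on $\{0\}\times[-1,1]$, except with probability $C\exp(-T_k^{1/25})$. The last inequality is \eqref{crude} with $N=M'+T_k$. For $S<T_k$ the same bound on $w^{M,-S}$ follows from \eqref{crude} directly. Since $k$ is arbitrary, the theorem holds with $\alpha=1/80$.
\end{proof}

\section{Ergodic measures and polynomial stability}

By Lemma \ref{wp} the slope is a Markov process on $\X$. Invariance of a measure refers to this process, unless translations are mentioned.

\begin{theorem}\label{stab}
For each $\rho\in\R$ the limit $w_*^\rho=\lim_{s\to-\infty}w^{\rho,s}$ exists locally uniformly on $\R^2$, in probability, and has the following properties.
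\begin{enumerate}
\item[(i)] The law $\mu_\rho$ of $w^\rho_*(0,\cdot)$ is invariant. It is also invariant and ergodic under translations, and
\[
\E w_*^\rho=\rho,\qquad\E a(w^\rho_*)=\bar a(\rho),\qquad\int\exp\bigl(\sup_{|x|\le1}|w(x)|^\alpha\bigr)\,\mu_\rho(dw)\le C .
\]
\item[(ii)] $\E|w^\rho(t,x)-w_*^\rho(t,x)|\le Ct^{-1/4}$ for $t\ge1$.
\item[(iii)] Let $u$ be any solution whose initial function is deterministic and satisfies $u(0,x)/x\to\rho$ as $|x|\to\infty$. Then $w(t,\cdot)-w^\rho_*(t,\cdot)\to0$ as $t\to\infty$, locally uniformly in probability.
\end{enumerate}
\end{theorem}

We first improve Lemma \ref{height} to the correct exponent. The argument is a Nash inequality anchored at a point, in the spirit of \cite{MO}.

\begin{lemma}\label{nash}
If the initial function is deterministic and $|w(0,\cdot)|\le M$, then for every $p\ge2$
\[
\E|u(t,x)-\E u(t,x)|^p\le C_p\,t^{p/4}.
\]
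\end{lemma}

\begin{proof}
We may take $x=0$. Let $\psi$ solve \eqref{back}, where $\varphi$ is a smooth probability density supported in $[-1,1]$. The primitives $\int_x^\infty\psi$ and $\int_{-\infty}^x\psi$ solve $\Psi_s+b\Psi_{xx}=0$. The exponential barriers with $\theta=\pm\tau^{-1/2}$ give
\begin{equation}\label{tail}
\int_{|x|>R}\psi(t-\tau,x)\,dx\le Ce^{-R/\sqrt\tau},\qquad\tau\ge1 .
\end{equation}
Consider a partition of $\R$ into intervals $I$ of length $r$, and put $m_I=\int_I\psi$. Since $\sup_I\psi\le m_I/r+\int_I|\psi_x|$,
\begin{equation}\label{part}
\|\psi\|_2^2\le\frac1r\sum_Im_I^2+\Bigl(\int b\psi_x^2\Bigr)^{1/2}\Bigl(\sum_Im_I^2\int_Ib^{-1}\Bigr)^{1/2}.
\end{equation}
Let $y(\tau)=\|\psi(t-\tau)\|_2^2$, so that $y'=-2\int b\psi_x^2$. With $r=\sqrt\tau$ we obtain
\[
y\le\tau^{-1/2}+C\bigl(-y'\sqrt\tau\,Z_\tau\bigr)^{1/2},\qquad Z_\tau=\frac1{\sqrt\tau}\int\frac{e^{-|x|/\sqrt\tau}}{b(t-\tau,x)}\,dx\ge1 .
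\]
Let $\tau\ge2$. If $y(\tau)\ge3\tau^{-1/2}$, then the first term on the right is at most $y/2$ throughout $[\tau/2,\tau]$. Thus $(1/y)'\ge c/(\sqrt\tau Z)$ on that interval. We integrate and use Jensen's inequality. In either case
\begin{equation}\label{nashb}
\|\psi(t-\tau)\|_2^2\le C\tau^{-1/2}\bar Z_\tau,
\end{equation}
where $\bar Z_\tau$ is the average of $Z$ over $[\tau/2,\tau]$. By Theorem \ref{moment}, each moment of $\bar Z_\tau$ is bounded uniformly in $t$ and $\tau$.

For $\tau\le2$ we use $\|\check\kappa*\psi\|_2\le\|\kappa\|_2$. Lemma \ref{lip}, \eqref{gauss} and Minkowski's inequality now prove the claim for $\la u(t),\varphi\ra$. Finally let $\varphi$ tend to $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
We begin with a compactness remark. Consider solutions with initial slope bounded by $M$. By Theorem \ref{moment}, the variables $\sup_y|w(t,x+y)|/\la y\ra$ have uniformly bounded moments. Lemma \ref{wp} then shows that
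\begin{equation}\label{tight}
\{w(t+\cdot,x+\cdot):t\ge R+1,\ x\in\R\}\ \text{ is tight in }C([-R,R]^2),
\end{equation}
uniformly over these solutions. For such fields, pointwise convergence in $L^1(\PP)$ implies locally uniform convergence in probability.

Let $S\ge T$ and $\eps=\rho'-\rho$. For $t\ge-T$ put $f=u^{\rho',-S}-u^{\rho,-T}-\eps x$ and $g=f_x+\eps$. These fields are stationary in $x$. They satisfy $f_t=(bg)_x$ and, by Kato's inequality, $|g|_t\le(b|g|)_{xx}$. Hence
\begin{equation}\label{energy}
\frac d{dt}\E f^2=-2\,\E[bg(g-\eps)],\qquad\frac d{dt}\E|g|\le0 .
\end{equation}
Take $\eps=0$ and $1\le T\le S\le2T$. By Lemma \ref{nash}, $\E f(-T)^2\le C\sqrt T$. Therefore
\[
\E|g(0)|\le\Bigl(\frac1T\int_{-T}^0\E[bg^2]\,dt\Bigr)^{1/2}\Bigl(\frac1T\int_{-T}^0\E b^{-1}dt\Bigr)^{1/2}\le CT^{-1/4}.
\]
Summation over dyadic scales proves the existence of $w^\rho_*$, and (ii).

By the bounds of Lemma \ref{wp}, $w^\rho_*$ is the slope of a solution on every interval $[s,\infty)$. It depends only on the past of $\xi$ and commutes with space-time shifts. The shifts of $\xi$ in either variable are ergodic. Together with Theorem \ref{moment} and the definition of $\bar a$, this proves (i). By (ii) and Lemma \ref{lip} we also have, now along all $T\to\infty$,
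\begin{equation}\label{lln}
A^\rho(T,0)/T\to\bar a(\rho)\quad\text{in }L^2(\PP).
\end{equation}

Next take $S=T=0$ and $\eps>0$ in \eqref{energy}, and average over a long time interval. Let $\eta=(w_*^{\rho'}-w_*^\rho)/\eps\ge0$, and let $b$ be the coefficient belonging to these two fields. We get
\begin{equation}\label{eta}
\E\eta=1,\qquad\E[b\eta^2]\le\E[b\eta]=\frac{\bar a(\rho')-\bar a(\rho)}{\rho'-\rho}\le1 .
\end{equation}
By H\"older's inequality, $1\le\E[b\eta^2]\,\E b^{-1}$ and $\E\eta^{3/2}\le\E[b\eta^2]^{3/4}(\E b^{-3})^{1/4}$. Thus
\begin{equation}\label{ell}
\bar a(\rho')-\bar a(\rho)\ge c(\rho'-\rho),\qquad\E\eta^{3/2}\le C .
\end{equation}

In the situation of (iii), $[u(0,x)-\rho x]_T\to0$ as $T\to\infty$. Fix $\eps,R>0$. By \eqref{lln}, \eqref{ell}, Lemma \ref{order} and symmetry,
\[
w^{\rho-\eps}(T,\cdot)\le w(T,\cdot)\le w^{\rho+\eps}(T,\cdot)\quad\text{on }[-R,R]
\]
with probability tending to one. At each point, both bounds are within $\eps+CT^{-1/4}$ of $w_*^\rho(T,\cdot)$ in $L^1(\PP)$. We conclude by \eqref{tight}, letting $T\to\infty$ and then $\eps\to0$.
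\end{proof}

\begin{cor}\label{class}
Let $\mu$ be an invariant probability measure on $\X$ under which the finite limit $\rho(w)=\lim_{|x|\to\infty}x^{-1}\int_0^xw$ exists almost surely. Then $\mu=\int\mu_{\rho(w)}\,\mu(dw)$. In particular, $\mu_\rho$ is the only invariant measure that is invariant and ergodic under translations and has integrable slope of mean $\rho$.
\end{cor}

\begin{proof}
Let $P_t$ be the Markov semigroup, and let $F$ be bounded and continuous. By (iii), $P_tF(w)\to\int F\,d\mu_{\rho(w)}$ for $\mu$-almost every $w$. Integrate against $\mu$. The last assertion follows from Birkhoff's theorem.
\end{proof}

\section{Hydrodynamic limit and fluctuations}

It remains to derive the limits \eqref{limits}. We first identify $\bar a'$ as the effective diffusivity of the linearized equation. Given a locally H\"older coefficient $0<b\le1$, let $\Theta$ be the bounded solution of
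\[
\Theta_r=b(\Theta_{xx}+1)\quad(t-T<r\le t),\qquad\Theta(t-T,\cdot)=0,
\]
and put $\Xi_T[b](t,x)=\Theta(t,x)/T\in[0,1]$.

For fixed $T$, the value $\Xi_T[b](0,0)$ is continuous under locally uniform convergence $b_n\to b$ of such coefficients. Indeed, the difference of the two solutions solves an equation with coefficient $b_n$ and source $(b_n-b)(\Theta_{xx}+1)$. The source tends to zero uniformly for $|x|\le R$. The boundary values at $|x|=R$ contribute at most $2T^2/R^2$, by the quadratic barrier.

The next lemma uses a stationary corrector, as in the theory of one-dimensional walks among dynamic conductances \cite{DS}.

\begin{lemma}\label{diff}
The function $\bar a$ is $C^1$ and $0<\bar a'<1$. For each $\rho$, $\Xi_T[a'(w_*^\rho)](0,0)\to\bar a'(\rho)$ in probability as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $b=a'(w^\rho_*)$. Take $\rho_n<\rho_n'$, both tending to $\rho$, and let $\eta_n,b_n$ be the corresponding fields in \eqref{eta}. Then $b_n\to b$ boundedly in probability. By \eqref{ell}, a subsequence of $\eta_n(0,0)$ converges weakly in $L^{3/2}(\PP)$. The shifts of the limit form a stationary field $\eta\ge0$ with $\E\eta=1$. Along the subsequence, the difference quotients of $\bar a$ converge to $D:=\E[b\eta]$.

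Passing to the limit in $\partial_t\eta_n=(b_n\eta_n)_{xx}$, we find that $\eta_t=(b\eta)_{xx}$ in the sense of distributions, almost surely. So there is a function $\Gamma$ with $\Gamma_{xx}=\eta$ and $\Gamma_t=b\eta$. It solves $\Gamma_t=b\Gamma_{xx}$ with these derivatives in $L^{3/2}_{loc}$, and is therefore classical by interior regularity \cite{LSU}. By the ergodic theorem it grows quadratically at any fixed time. Being nondecreasing in $t$, it does so locally uniformly in time.

Subtract an affine function of $x$ so that $\Gamma(-T,0)=\Gamma_x(-T,0)=0$. Applying \eqref{fluxcomp} to $\Gamma-x^2/2-\Theta$ on $[-T,0]$ gives
\[
\Bigl|\frac1T\int_{-T}^0(b\eta)(r,0)\,dr-\Xi_T[b](0,0)\Bigr|\le3\Bigl[\int_0^x(\eta(-T,y)-1)\,dy\Bigr]_T .
\]
The right side tends to zero in probability, by stationarity and the ergodic theorem in $x$. By the ergodic theorem in $t$, $\Xi_T[b](0,0)\to D$. In particular $D$ depends neither on the sequences nor on the subsequence. So $\bar a$ is strictly differentiable at every point, and hence $C^1$, with $\bar a'(\rho)=D$.

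By \eqref{ell}, $D>0$. By \eqref{eta} and weak lower semicontinuity, $\E[b\eta^2]\le1$. If $D=1$, then $b\eta=\eta$, so $\E\eta^2\le1$ and $\eta=b=1$. This would mean $w_*^\rho\equiv0$, which is impossible because $W_x\not\equiv0$.
\end{proof}

Let $\bar u_0\in C^1(\R)$ with $|\bar u_0'|\le M$. The equation $\bar w_t=\bar a(\bar w)_{xx}$ is uniformly parabolic for $|\bar w|\le M$. By approximation and the De Giorgi--Nash estimates, it has a continuous weak solution with $\bar w(0)=\bar u_0'$ and $|\bar w|\le M$. Put
\[
\bar P(t,x)=\int_0^x\bar u_0\,dy+\int_0^t\bar a(\bar w(r,x))\,dr,\qquad\bar u=\bar P_x,\qquad D(t,x)=\bar a'(\bar w(t,x)).
\]
Then $\bar P_{xx}=\bar w$, and $\bar P_t=\bar a(\bar P_{xx})$ holds classically. Thus $\bar u$ solves the first equation in \eqref{limits}. It is unique in this class by the maximum principle for $\bar P$.

Let $u_L$ solve \eqref{spde} with $u_L(0,x)=L\bar u_0(x/L)$, and let $w_L$ be its slope. Set
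\[
U_L(t,x)=L^{-1}u_L(L^2t,Lx),\qquad\xi_L(t,x)=L^{3/2}\xi(L^2t,Lx).
\]
Then $\xi_L$ is again a standard white noise. Let $\mathcal G$ be the fundamental solution of $\partial_t-\partial_x(D\partial_x\,\cdot\,)$. It is continuous for $s<t$ and has Gaussian bounds \cite{Ar}. Define
\[
h_L(t,x)=\sigma\int_0^t\!\!\int\mathcal G(t,x;s,y)\,\xi_L(ds,dy).
\]
This is the solution of the second equation in \eqref{limits} with zero initial value and noise $\xi_L$. Its law does not depend on $L$.

\begin{theorem}\label{fluct}
For all $t>0$, $x\in\R$ and $p<\infty$, as $L\to\infty$,
\[
U_L(t,x)\to\bar u(t,x)\qquad\text{and}\qquad\sqrt L\,\bigl(U_L(t,x)-\E U_L(t,x)\bigr)-h_L(t,x)\to0
\]
in $L^p(\PP)$. In particular, the finite-dimensional distributions of $\sqrt L(U_L-\E U_L)$ converge, with all moments, to those of $h_1$.
\end{theorem}

\begin{proof}
\emph{Step 1: the hydrodynamic limit.} We use a form of the perturbed test function method \cite{Ev}. Put
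\[
\Phi_L^\rho(t,x)=L^{-2}\Phi[u_L,u^\rho](L^2t,Lx),\qquad P_L^\rho=\Phi_L^\rho+\rho x^2/2+\bar a(\rho)t .
\]
The functions $\Phi_L^{-M}$, and $\Phi_L^\rho-\Phi_L^{\rho'}$ for $\rho<\rho'$, are convex in $x$ and $\pi$-Lipschitz in $t$. Their initial values do not depend on $L$. So they are precompact for locally uniform convergence. By \eqref{lln}, $P_L^\rho-P_L^{\rho'}\to0$ pointwise in probability, and hence locally uniformly.

Any sequence $L\to\infty$ has a subsequence along which this holds almost surely, for all $\rho,\rho'$ in a countable dense set containing $-M$. Fix such a realization and a limit point $P$ of $P_L^{-M}$. It is also the limit of $P_L^\rho$ for each $\rho$ in the set. The difference $P-\bar P$ vanishes at time $0$ and is bounded on bounded time intervals.

Suppose that $P-\bar P-\delta(x^2+3t)$ has a positive maximum over $[0,t_1]\times\R$ for some $\delta>0$. By \eqref{lin}, $\Phi_L^\rho$ satisfies $\Phi_t\le(\Phi_{xx})_+$. This inequality passes to locally uniform limits in the viscosity sense. At the maximum point we thus have
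\[
\bar a(\bar w)+3\delta-\bar a(\rho)\le(\bar w+2\delta-\rho)_+ .
\]
Letting $\rho$ tend to the value of $\bar w$ there gives $3\delta\le2\delta$, which is false. So $P\le\bar P$, and in the same way $P\ge\bar P$.

Hence $P_L^\rho\to\bar P$ locally uniformly in probability, for every $\rho$. By the convexity noted above and the continuity of $\bar P_x$, the $x$-derivatives converge too:
\begin{equation}\label{unif}
f_L^\rho(t,x):=U_L(t,x)-L^{-1}u^\rho(L^2t,Lx)\to\bar u(t,x)-\rho x
\end{equation}
locally uniformly in probability. Taking $\rho=0$ and applying Lemma \ref{nash} to $u^0$ and $u_L$ proves the first assertion.

\smallskip
\emph{Step 2: local equilibrium.} Let $K\subset(0,\infty)\times\R$ be a compact rectangle. Cover it by non-overlapping boxes $Q$ of width $r$ and duration $r^2$, and let $\rho$ be the value of $\bar w$ at the centre of $Q$. Since $\bar P_t$ and $\bar P_{xx}$ are continuous, the oscillation of $\bar u-\rho x$ on the doubled box is less than $r\omega(r)$, where $\omega(r)\to0$ as $r\to0$.

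The function $f=f_L^\rho$ solves $f_t=(bf_x)_x$ with $b\le1$. By \eqref{unif} and Caccioppoli's inequality, $\int_Qbf_x^2\le C\omega(r)^2|Q|$ with probability tending to one. The Cauchy--Schwarz inequality and Theorem \ref{moment} give
\[
\limsup_{L\to\infty}\E\int_Q|w_L-w^\rho|(L^2s,Ly)\,ds\,dy\le C\omega(r)|Q| .
\]
We now use Theorem \ref{stab}(ii) and $\E|w_*^\rho-w_*^{\rho'}|=|\rho-\rho'|$, and let $r\to0$. For every fixed $(s',y')$ it follows that
\[
\int_K\E\bigl|w_L-w_*^{\bar w(s,y)}\bigr|(L^2s+s',Ly+y')\,ds\,dy\to0 .
\]
By \eqref{tight} the convergence is locally uniform in $(s',y')$, in measure on the product of $K$ with the probability space.

Write $\Xi_{L,T}(s,y)=\Xi_T[a'(w_L)](L^2s,Ly)$. The continuity of $\Xi_T$, the stationarity of $w_*^\rho$ and Lemma \ref{diff} imply
\begin{equation}\label{loceq}
\lim_{T\to\infty}\ \limsup_{L\to\infty}\ \int_K\E|\Xi_{L,T}-D|\,ds\,dy=0 .
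\end{equation}

\smallskip
\emph{Step 3: replacement of the diffusivity.} Fix $(t,x)$. From here on, constants may depend on this point. Let $\varphi_L$ be a smooth probability density supported in $[x-1/L,x+1/L]$. Put $\beta(s,y)=a'(w_L(L^2s,Ly))$, and let $\psi_L$ solve \eqref{back} with coefficient $\beta$ and terminal value $\varphi_L$. After rescaling, \eqref{tail} and \eqref{nashb} state that for $t-s\ge2L^{-2}$
\begin{equation}\label{psib}
\int_{|y-x|>R}\psi_L(s,y)\,dy\le Ce^{-R/\sqrt{t-s}},\qquad\E\|\psi_L(s)\|_2^2\le C(t-s)^{-1/2}.
\end{equation}
Fix $\delta\in(0,t)$, and put $S_\delta=(0,t-\delta)\times\R$ and $g=\partial_y\psi_L$. The energy identity gives $\E\int_{S_\delta}\beta g^2\le C_\delta$ for large $L$. So for every random field $\chi$,
\begin{equation}\label{cs}
\E\int_{S_\delta}|\chi g|\le C_\delta\Bigl(\E\int_{S_\delta}\chi^2\beta^{-1}\Bigr)^{1/2}.
\end{equation}
For deterministic $\chi$ the right side is at most $C_\delta\|\chi\|_2$, by Theorem \ref{moment}. We claim that
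\begin{equation}\label{repl}
\E\Bigl|\int_{S_\delta}\chi\,(\beta-D)\,g\Bigr|\to0\qquad\text{for all deterministic }\chi\in L^2(S_\delta).
\end{equation}

By \eqref{cs} we may assume that $\chi\in C_c^\infty(S_\delta)$. Fix $T$, let $L$ be large, and put $\tau=T/L^2$. Let $\Theta^s$ be the bounded solution of $\Theta_r=\beta(\Theta_{yy}+\chi)$ on $[s-\tau,s]$ with zero initial value. Since $g_r=-(\beta g)_{yy}$,
\begin{equation}\label{dual}
\int_{s-\tau}^s\!\int\chi\beta g\,dy\,dr=\int\Theta^s(s,y)\,g(s,y)\,dy .
\end{equation}
Because $\chi$ is smooth with compact support, for $r\in[s-\tau,s]$ and all $y,z$ we have
\[
|\chi(r,z)-\chi(s,y)|\le C\sqrt\tau\,e^{-|y|}\cosh\frac{z-y}{\sqrt\tau}.
\]
Use a multiple of $r'e^{r'/\tau}\cosh((z-y)/\sqrt\tau)$, where $r'=r-s+\tau$, as a barrier. This gives
\[
\bigl|\Theta^s(s,y)-\tau\chi(s,y)\,\Xi_{L,T}(s,y)\bigr|\le C\tau^{3/2}e^{-|y|}.
\]
Integrating \eqref{dual} in $s$ and dividing by $\tau$, we obtain
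\[
\Bigl|\int_{S_\delta}\chi(\beta-\Xi_{L,T})g\Bigr|\le C\sqrt\tau\int_{S_\delta}e^{-|y|}|g| .
\]
By \eqref{cs}, the expectation of the right side vanishes as $L\to\infty$. By \eqref{cs}, \eqref{loceq} and $\E\beta^{-2}\le C$, the term $\E\int|\chi(\Xi_{L,T}-D)g|$ vanishes as $L\to\infty$ and then $T\to\infty$. This proves \eqref{repl}.

\smallskip
\emph{Step 4: convergence of $\psi_L$.} Let $\bar\psi(s,y)=\mathcal G(t,x;s,y)$. Given $s\in(0,t)$ and $\zeta_0\in C_c^\infty(\R)$, let $\zeta$ be the finite energy solution of $\zeta_r=(D\zeta_y)_y$ with $\zeta(s)=\zeta_0$. It is bounded and continuous. For $\delta<t-s$,
\[
\la\psi_L(t-\delta),\zeta(t-\delta)\ra-\la\psi_L(s),\zeta_0\ra=\int_s^{t-\delta}\!\!\int\zeta_y(\beta-D)g ,
\]
which tends to zero in $L^1(\PP)$ by \eqref{repl}. By the first bound in \eqref{psib}, the first term on the left is close to $\zeta(t,x)=\la\bar\psi(s),\zeta_0\ra$ when $\delta$ is small, uniformly for large $L$. So $\psi_L(s)\to\bar\psi(s)$ weakly as probability measures, in probability. In particular, for each $\delta$,
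\[
\E\int_{S_\delta}\psi_L\bar\psi\to\int_{S_\delta}\bar\psi^2 .
\]

Apply \eqref{part} to $\psi_L$ with a fixed $r\le1$, integrate over $s<t-\delta$, and take expectations. The masses $m_I$ converge in probability to those of $\bar\psi$, and $m_I\le Ce^{-c|y|}$ for $y\in I$. So the first term has a limit, which is at most $\int_{S_\delta}\bar\psi^2$. In the second term we use $m_I^2\le C\sqrt r\,\|\psi_L\|_2\,e^{-c|y|}$. By \eqref{psib} and Theorem \ref{moment}, that term is at most $C_\delta r^{1/4}$. Letting $r\to0$ gives $\limsup_L\E\int_{S_\delta}\psi_L^2\le\int_{S_\delta}\bar\psi^2$. Hence
\begin{equation}\label{strong}
\E\int_{S_\delta}|\psi_L-\bar\psi|^2\to0 .
\end{equation}

\smallskip
\emph{Step 5: conclusion.} The function $U_L$ solves \eqref{spde} with white noise $\xi_L$ and kernel $L^{-1/2}\kappa_L$, where $\kappa_L=L\kappa(L\,\cdot)$. By Lemma \ref{lip} and \eqref{gauss},
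\[
\operatorname{Var}\bigl(\sqrt L\,\la U_L(t),\varphi_L\ra-h_L(t,x)\bigr)\le C\,\E\int_0^t\|\check\kappa_L*\psi_L(s)-\sigma\bar\psi(s)\|_2^2\,ds .
\]
The part $s<t-\delta$ tends to zero by \eqref{strong}. For the remaining part we use \eqref{psib}, and $\|\check\kappa_L*\psi_L\|_2^2\le CL$ when $t-s\le2L^{-2}$. This bounds it by $C(\sqrt\delta+L^{-1})$. So the variance tends to zero.

By Theorem \ref{moment}, $U_L(t,x)-\la U_L(t),\varphi_L\ra$ is of order $L^{-1}$ in $L^2(\PP)$. The second assertion follows for $p=2$. Lemma \ref{nash} bounds all higher moments, so it holds for every $p$.
\end{proof}

For affine data the theorem gives explicit asymptotics. It also identifies the large-scale shape of the curve in equilibrium.

\begin{cor}\label{flat}
Let $\rho\in\R$ and $D=\bar a'(\rho)$.
\begin{enumerate}
\item[(i)] As $t\to\infty$, $t^{-1/4}u^\rho(t,0)$ converges in law, with all moments, to a centred Gaussian variable of variance $\sigma^2/\sqrt{2\pi D}$.
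\item[(ii)] Under $\mu_\rho$, the finite-dimensional distributions of $X_L(x)=L^{-1/2}\int_0^{Lx}(w-\rho)\,dy$ converge to those of a two-sided Brownian motion with variance $\sigma^2|x|/(2D)$.
\item[(iii)] The rate in Theorem \ref{stab} is optimal:
\[
\liminf_{t\to\infty}\ t^{1/4}\,\E|w^\rho(t,0)-w_*^\rho(t,0)|>0 .
\]
\end{enumerate}
\end{cor}

\begin{proof}
For $\bar u_0(x)=\rho x$ we have $u_L=u^\rho$ and $\E U_L=\rho x$, and $\mathcal G$ is the heat kernel with diffusivity $D$. The variance of $h_1(1,0)$ is $\sigma^2\int_0^1(8\pi Ds)^{-1/2}ds$. This proves (i).

Realize $X_L$ with $w=w_*^\rho(KL^2,\cdot)$, and put
\[
Y_{L,K}(x)=L^{-1/2}\bigl(v^\rho(KL^2,Lx)-v^\rho(KL^2,0)\bigr).
\]
By stationarity and Theorem \ref{stab}(ii),
\begin{equation}\label{XY}
\E|X_L(x)-Y_{L,K}(x)|\le|x|\sqrt L\;\E|w^\rho-w_*^\rho|(KL^2,0)\le C|x|K^{-1/4}.
\end{equation}
By Theorem \ref{fluct}, $Y_{L,K}$ converges as $L\to\infty$ to a centred Gaussian process with stationary increments and variance
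\[
V_K(x)=\frac{\sigma^2}{2\pi D}\int_\R\frac{1-\cos kx}{k^2}\bigl(1-e^{-2DKk^2}\bigr)\,dk .
\]
As $K\to\infty$ this increases to $V_\infty(x)=\sigma^2|x|/(2D)$, which proves (ii).

For (iii), take $K=x=1$ and $L=\sqrt t$ in the first inequality of \eqref{XY}. Its left side is at least $\E|X_L(1)|-\E|Y_{L,1}(1)|$. By (ii), Fatou's lemma and Theorem \ref{fluct}, the lower limit of this difference is at least $\sqrt{2/\pi}\,\bigl(V_\infty(1)^{1/2}-V_1(1)^{1/2}\bigr)>0$.
\end{proof}

\end{document}
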